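\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{Cell polarisation in 1D: the universal blow-up profile and optimal rates of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the drift-diffusion equation on the half-line whose drift is the boundary value of the density. Every solution of supercritical mass is shown to blow up in the same way: an exponential layer of mass exactly one collapses at a log-log rate, which we compute to three terms, and leaves behind a density with a universal singularity. This answers a question of Lepoutre, Meunier and Muller. It follows from a classification of the blow-up rates of the supercooled Stefan problem on a half-line. We also obtain the optimal algebraic rates of convergence for subcritical and critical mass.
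\end{abstract}

\section{Introduction}

This paper is devoted to the problem
\begin{equation}\label{main}
\left\{
\begin{aligned}
&\partial_t n-\partial_{xx}n=n(t,0)\,\partial_x n,\qquad x>0,\\
&\partial_x n(t,0)+n(t,0)^2=0,\qquad n(0,\cdot)=n^0\ge0,
\end{aligned}
\right.
\end{equation}
whose solutions keep a constant mass $M=\int_0^\infty n^0\,dx\in(0,\infty)$. It is the one-dimensional version of a model of cell polarisation studied by Calvez, Hawkins, Meunier and Voituriez \cite{CHMV}: molecular markers diffuse in the cell, and those on the membrane attract the others. The reference profiles are
\[
\nu_\alpha(x)=\alpha e^{-\alpha x},\qquad G_\alpha(y)=\alpha e^{-\alpha y-y^2/2}.
\]

Solutions are global when $M\le1$. For $M>1$, blow-up was proved in \cite{CHMV} for non-increasing data. Lepoutre, Meunier and Muller \cite{LMM} removed the monotonicity assumption and left the blow-up profile as an open question. More recently, Baker, Hambly and Jettkant \cite{BHJ} showed that an atom of mass at least one forms at the blow-up time $T$. They deduced that $\int_t^Tn(t',0)\,dt'$ is an upper function for Brownian motion, so that it is not $O(\sqrt{T-t})$.

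Our main result answers the question of \cite{LMM}. It requires no condition on the shape of the datum, on its moments, or on the size of $M-1$.

\begin{theorem}\label{th:BU}
Let $n$ be a solution of \eqref{main} with $M>1$, let $T$ be its blow-up time, and set $a(t)=n(t,0)$ and $L(t)=\log|\log(T-t)|$. Then, as $t\to T$,
\begin{equation}\label{rate}
(T-t)\,a(t)^2=L(t)+\frac52\log L(t)-\frac12\log\pi+o(1).
\end{equation}
Moreover, there is a function $n^*\ge0$ of mass $M-1$ such that
\begin{equation}\label{profile}
\lim_{t\to T}\big\|n(t,\cdot)-\nu_{a(t)}-n^*\big\|_{L^1}=0,
\end{equation}
and
\begin{equation}\label{final}
n^*(x)\sim\frac{1}{2x\,|\log x|\,(\log|\log x|)^2}\qquad\text{as }x\to0.
\end{equation}
\end{theorem}

As noted in \cite{LMM}, equation \eqref{main} is a Stefan problem in disguise. If $s'=a$, the function $u(t,x)=\int_0^{x-s(t)}n(t,y)\,dy$ solves the supercooled Stefan problem
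\begin{equation}\label{stefan}
u_t=u_{xx}\ \text{ for }x>s(t),\qquad u(t,s(t))=0,\qquad s'(t)=u_x(t,s(t)).
\end{equation}
This $u$ is nondecreasing in $x$, but we can classify the singularities of \eqref{stefan} without that property.

\begin{theorem}\label{th:stefan}
Let $(u,s)$ be a smooth solution of \eqref{stefan} for $0<t<T<\infty$, with $u\ge0$ bounded. Assume that, as $t\to T$, $s$ has a finite limit $s(T)$ and $a=s'$ is unbounded. Then one of the following holds:
\begin{itemize}
\item[(a)] $a$ satisfies \eqref{rate};
\item[(b)] $s(T)-s(t)\sim c\,(T-t)^{1/m}$ for some $c>0$ and some integer $m\ge3$.
\end{itemize}
If $u$ is nondecreasing in $x$, then (a) holds.
\end{theorem}

At leading order, these behaviours and the corresponding final temperatures were discovered by Herrero and Vel\'azquez \cite{HV}, who constructed solutions displaying them in a domain with an insulated wall. See \cite{KE} for further formal asymptotics, and \cite{AV} for the log-log law in curve shortening. The point of Theorem \ref{th:stefan} is that it covers every solution. The closest general results that we know of are those of Munoz \cite{Munoz}. He proves that singular times are locally finite and that $T-t\le C(s(T)-s(t))^2$ before a jump of the front, and he leaves the sharpness of this bound open. For the ordinary Stefan problem, radial singularities in dimension two and higher were recently classified in \cite{KW}.

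We also sharpen the convergence results of \cite{LMM}. For $M<1$, the entropy argument given there yields the rate $t^{-1/2}$ in $L^1$ (see Remark \ref{rem:32} about the stated exponent). The optimal rate is $t^{-1}$.

\begin{theorem}\label{th:sub}
Let $M<1$ and $\int_0^\infty x^2n^0\,dx<\infty$, and define $\alpha$ by $\int_0^\infty G_\alpha=M$. Then
\[
\Big\|n(t,\cdot)-\frac1{\sqrt{1+2t}}G_\alpha\Big(\frac{\cdot}{\sqrt{1+2t}}\Big)\Big\|_{L^1}\le\frac C{1+t},
\]
and this rate is attained.
\end{theorem}

For $M=1$, it is shown in \cite{LMM} that the relative entropy $H(n|\nu_\alpha)=\int n\log(n/\nu_\alpha)$ is $O(t^{-\beta})$ for all $\beta<2/3$ when the second moment is finite, and $O(t^{-1})$ under a third moment condition. The next result gives $o(t^{-1})$ and $o(t^{-2})$ respectively.

\begin{theorem}\label{th:crit}
Let $M=1$ and $\int_0^\infty x^pn^0\,dx<\infty$ for some $p\ge1$, and set $\alpha^{-1}=\int_0^\infty xn^0\,dx$. Then $H(n(t)|\nu_\alpha)=o(t^{1-p})$ as $t\to\infty$. The exponent is optimal for every $p$.
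\end{theorem}

The paper is organised as follows. Section \ref{sec:facts} gathers the tools. Section \ref{sec:super} treats blow-up and proves Theorems \ref{th:stefan} and \ref{th:BU}, in this order. Sections \ref{sec:sub} and \ref{sec:crit} deal with subcritical and critical mass, and do not depend on Section \ref{sec:super}.

\section{Some preliminary facts}\label{sec:facts}

We write $N(t,x)=\int_0^xn(t,y)\,dy$, so that $N_t=N_{xx}+aN_x$ and $N(t,0)=0$. We take $n^0$ bounded and uniformly continuous, and use the classical theory of \eqref{stefan} \cite{FP77,FP81}. It gives a unique maximal solution on an interval $[0,T)$. This solution is smooth and positive for $t>0$, with bounded derivatives on compact subintervals of $(0,T)$. It is global if $M\le1$, and $a$ is unbounded if $T<\infty$.

\begin{remark}
The regularity of $n^0$ is not a restriction. A weak solution $n_1$ in the sense of \cite{CHMV,LMM} belongs to $W^{1,1}(\R_+)$ at almost every time. From such a time on it coincides with the classical solution $n_2$. Indeed, as long as $n_2\le\xi$, Kato's inequality gives
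\[
\frac d{dt}\int_0^\infty|N_1-N_2|e^{-\xi x}dx\le(\xi^2+\xi a_1)\int_0^\infty|N_1-N_2|e^{-\xi x}dx,
\]
because the boundary term $-|a_1-a_2|$ absorbs the source $|a_1-a_2|\int n_2e^{-\xi x}dx$.
\end{remark}

The Laplace transform $\hat n(t)=\int_0^\infty ne^{-\xi x}dx$ satisfies $\hat n'=\xi^2\hat n+\xi a(\hat n-1)$; see \cite{BH} for a systematic use of such identities. If $M>1$, choose $\xi>0$ with $\hat n(0)>1$. Since $\hat n\le M$, we get
\[
\xi^2t+\xi\,(s(t)-s(0))\le\log\frac{M-1}{\hat n(0)-1}.
\]
Thus $T$ and $s(T)$ are finite, and the hypotheses of Theorem \ref{th:stefan} are met.

We shall use two results on linear equations.

\medskip\noindent
\textbf{Zero number} \cite{Ang} (see also \cite{Lou}). Let $v$ be a smooth solution of $v_t=v_{xx}+\beta v_x+\gamma v$, with smooth coefficients, for $t_0\le t<T$ and $\xi_1(t)\le x\le\xi_2(t)$, where $\xi_1<\xi_2$ are smooth. Assume that $v$ never vanishes on $\xi_2$, and vanishes either never or identically on $\xi_1$. Then for $t>t_0$ the number of zeros of $v(t,\cdot)$ is finite and non-increasing, and it drops whenever there is a multiple zero, the endpoint included. In particular all zeros are simple for $t$ close to $T$.

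\medskip\noindent
\textbf{Backward uniqueness} \cite{ESS}. A bounded solution of the heat equation on $[t_0,T]\times[x_0,\infty)$ which vanishes at time $T$ is identically zero. No boundary condition is required.

\medskip
Our starting point is a boundary condition hidden in \eqref{stefan}. Set $\rho=u_x$. By the Hopf lemma, $\rho(t,s(t))=a(t)>0$.

\begin{lemma}\label{lem:psi}
Where $\rho>0$, let $\phi=\log\rho$, $k=\phi_{xx}$ and $\psi=\phi_{xxx}$. Then
\[
k_t=k_{xx}+2\phi_xk_x+2k^2,\qquad \psi_t=\psi_{xx}+2\phi_x\psi_x+6k\psi .
\]
At $x=s(t)$ we have $\psi=0$ and $(a^{-2})''=-2a^{-2}\psi_x$.
\end{lemma}

\begin{proof}
The equations follow from $\phi_t=\phi_{xx}+\phi_x^2$. Differentiating $u(t,s(t))=0$ gives $\rho_x=-a^2$, so $\phi=\log a$ and $\phi_x=-a$ on the front. Differentiating these two relations along the front gives
\[
a'/a=k,\qquad -a'=\psi-2ak+ak=\psi-a'.
\]
Hence $\psi=0$ there. One more differentiation gives $(a'/a)'=\psi_x+2(a'/a)^2$, which is the last identity.
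\end{proof}

Finally, let $\Gamma_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$. We extend $u$ and $\rho$ by zero for $x<s(t)$. Then $u_t-u_{xx}=-a\,\delta_{s(t)}$, that is,
\begin{equation}\label{Du}
u(t,x)=(\Gamma_t*u(0))(x)-\int_0^ta(\tilde t)\,\Gamma_{t-\tilde t}\big(x-s(\tilde t)\big)\,d\tilde t .
\end{equation}

\section{Supercritical mass and the blow-up profile}\label{sec:super}

We work under the assumptions of Theorem \ref{th:stefan}. We first show that the speed of the front, in self-similar units, is monotone. We then turn an exact integral equation for the front into a system of two differential inequalities. Its two possible behaviours are cases (a) and (b).

We normalise $s(T)=0$, and we move the origin of time towards $T$ whenever convenient. In particular $u$ is smooth up to $t=0$, with bounded derivatives. Set
\[
\tau=T-t,\qquad\theta=-\log\tau,\qquad\sigma=-s,\qquad\lambda=\frac{\sigma}{2\sqrt\tau},\qquad\mu=a\sqrt\tau .
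\]
We regard these quantities as functions of $t$, $\tau$ or $\theta$ as needed. Since $d\sigma/d\tau=a$,
\begin{equation}\label{lm}
\lambda(\tau)=\int_0^1\mu(r\tau)\,\frac{dr}{2\sqrt r},\qquad\frac{d\lambda}{d\theta}=\frac{\lambda-\mu}2 .
\end{equation}

We use a variant of the usual potential of the Stefan problem \cite{HV,Munoz}: let $q=\tau$ for $x\le s(t)$, and
\[
q(t,x)=\tau+\int_{s(t)}^x(x-y)\,(u(t,y)-1)\,dy\qquad\text{for }x>s(t).
\]
This function is $C^1$, and $q_t=q_{xx}=u-1$ for $x>s(t)$. Hence $q_t-q_{xx}=-\mathbf 1_{\{x<s(t)\}}$ on $\R$. It extends continuously to $t=T$, with $q(T,x)=0$ for $x\le0$. For $x>0$, both $q$ and $u$ are smooth up to $t=T$ and analytic in $x$.

Let $E(z)=\pi^{-1/2}\int_z^\infty e^{-r^2}dr$, and let $h_t$ be the entire function $\Gamma_\tau*q(t,\cdot)$. Duhamel's formula gives
\begin{align}
h_t(x)&=h_0(x)-\int_\tau^TE\Big(\lambda(\tilde\tau)+\frac x{2\sqrt{\tilde\tau}}\Big)d\tilde\tau,\label{Dh}\\
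q(T,x)&=h_0(x)-\int_0^TE\Big(\lambda+\frac x{2\sqrt\tau}\Big)d\tau.\label{Dq}
\end{align}
Since $q_{xx}$ is bounded, so is $h_t''(0)$. As $E''(\lambda)=\frac2{\sqrt\pi}\lambda e^{-\lambda^2}$, we deduce from \eqref{Dh} that
\begin{equation}\label{int}
\int_0^T\lambda e^{-\lambda^2}\,\frac{d\tau}\tau<\infty .
\end{equation}

\subsection{Monotonicity of the rescaled speed}

\begin{lemma}\label{lem:x1}
There is $x_1>0$ at which none of the functions $q(T,\cdot)$, $\rho(T,\cdot)$ and $\partial_x^3\log|\rho(T,\cdot)|$ vanishes.
\end{lemma}

\begin{proof}
Otherwise, by analyticity and since $q_{xxx}=\rho$, we have $\rho(T,x)=ce^{\beta x-\gamma x^2}$ on $(0,\infty)$, possibly with $c=0$. As $\rho$ is bounded on $[0,T]\times[1,\infty)$, we may assume that $\gamma>0$, or that $\gamma=0$ and $\beta\le0$. Such a function is the value at time $T$ of a Gaussian or exponential solution $g$ of the heat equation on some strip $[t_0,T]\times\R$, and $g$ is bounded for $x\ge s(0)$. Backward uniqueness gives $\rho=g$ for $x\ge1$, and analyticity extends this to $x\ge s(t)$. Then $a$ is bounded, a contradiction.
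\end{proof}

\begin{proposition}\label{prop:mono}
For $t$ close to $T$, the functions $\mu\le\lambda$ increase to $+\infty$. Moreover $(a^{-2})'\to0$ as $t\to T$.
\end{proposition}

\begin{proof}
We first apply the zero number theorem to $\rho$ on $[s(t),x_1]$. For $t$ close to $T$, its zeros are simple and their number is constant. If there are none, set $\zeta(t)=x_1$. Otherwise the first zero $\zeta_0(t)$ is smooth, and $\psi=-2(\zeta_0-x)^{-3}+O(1)$ on its left, locally uniformly in $t<T$. We can then choose a smooth curve $s<\zeta<\zeta_0$ on which $\psi<0$.

In both cases, for $t$ close to $T$, the function $\psi$ solves a linear equation with smooth coefficients on $[s(t),\zeta(t)]$, vanishes on $s$, and does not vanish on $\zeta$. Hence its zero at $s(t)$ is eventually simple. By Lemma \ref{lem:psi}, $b=a^{-2}$ is convex or concave near $T$.

It follows that $b$ is eventually monotone, so $a$ increases to $+\infty$ and $b(T)=0$. The slope $b/\tau=\mu^{-2}$ is therefore monotone too. Thus $\mu$ has a limit in $[0,\infty]$, and $\lambda$ has the same limit by \eqref{lm}. By \eqref{int}, this limit is $0$ or $\infty$.

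Suppose that it is $0$. Then $\int_0^T\lambda\,d\tau/\tau<\infty$. Differentiate \eqref{Du} and average the two one-sided limits at $x=s(t)$:
\[
\frac{a(t)}2=(\Gamma_t*\rho(0))(s(t))+\int_0^t\frac{s(t)-s(\tilde t)}{2(t-\tilde t)}\,\Gamma_{t-\tilde t}\big(s(t)-s(\tilde t)\big)\,a(\tilde t)\,d\tilde t .
\]
We may assume that $a$ increases on $[0,T)$. Then $s$ is convex, so the quotient is at most $\lambda(\tilde\tau)/\sqrt{\tilde\tau}$, where $\tilde\tau=T-\tilde t$. Splitting at $\tilde\tau=2\tau$, we bound the integral by
\[
a(t)\int_\tau^T\frac{\lambda(\tilde\tau)\,d\tilde\tau}{\sqrt{4\pi\tilde\tau(\tilde\tau-\tau)}}\le a(t)\Big(\sup_{(0,T)}\lambda+\int_0^T\lambda\,\frac{d\tilde\tau}{\tilde\tau}\Big).
\]
This is at most $a(t)/4$ if the origin of time is close enough to $T$. Hence $a\le4\|\rho(0)\|_\infty$, a contradiction.

So $\mu$ increases to $+\infty$, and the claims on $\lambda$ follow from \eqref{lm}. Finally $b'$ is monotone and $b/\tau\to0$, whence $b'\to0$.
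\end{proof}

From now on $\lambda$ and $\mu$ are monotone, and $2\le\mu\le\lambda$, on the whole time interval.

\subsection{A reduced equation for the front}

Let $\kappa:(0,y_0]\to(0,T]$ be the inverse of $\tau\mapsto\sigma$. Let $\Lambda(y)=y/(2\sqrt{\kappa(y)})$ be the value of $\lambda$ when $\sigma=y$. We define
\[
\omega(y)=e^{-\Lambda(y)^2/5},\quad A(y)=\frac18\int_0^{\kappa(y)}E''(\lambda)\frac{d\tau}\tau,\quad D(y)=y+y\int_y^{y_0}\frac{\omega(\eta)}{\eta^2}\,d\eta .
\]
These functions are positive and tend to $0$ with $y$, and $\omega$ is increasing. From
\begin{equation}\label{dtau}
d\tau=\frac{\sigma\,d\sigma}{2\lambda\mu}\le\sigma\,d\sigma,\qquad\frac{d\tau}\tau=\frac{2\lambda}\mu\,\frac{d\sigma}\sigma,
\end{equation}
and the definition of $D$, we get
\begin{equation}\label{AD}
0\le yA'\le C\omega,\qquad yD'=D-\omega .
\end{equation}
Restricting the integral in $D$ to $[4y,8y]$ gives $\omega(4y)\le8D(y)$ for small $y$. Consequently,
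\begin{equation}\label{slow}
\omega(4y)+D(2y)+D(y/2)+|A(4y)-A(y)|\le CD(y).
\end{equation}
We also need the function
\begin{equation}\label{Psi}
\Psi(\lambda)=\frac12\int_{\lambda/2}^\infty E(\lambda-z)\frac{dz}{z^3}=\frac1{4\lambda^2}\Big(1+\frac3{2\lambda^2}+O(\lambda^{-4})\Big).
\end{equation}
The expansion follows from an integration by parts, which gives
\[
\Psi(\lambda)=\frac{E(\lambda/2)}{\lambda^2}+\frac1{4\sqrt\pi}\int_{-\lambda/2}^\infty\frac{e^{-r^2}}{(\lambda+r)^2}\,dr .
\]

We now exploit the vanishing of \eqref{Dq} at $x=-y<0$. Write $z=y/(2\sqrt\tau)=\lambda y/\sigma$, and set
\begin{gather*}
R_m=E(\lambda-z)-\sum_{j=0}^m\frac{(-z)^j}{j!}E^{(j)}(\lambda),\\
c_j=\frac1{j!}\Big(h_0^{(j)}(0)-\int_0^T\frac{E^{(j)}(\lambda)}{(2\sqrt\tau)^j}\,d\tau\Big)=\lim_{t\to T}\frac{h_t^{(j)}(0)}{j!},
\end{gather*}
whenever the integral converges absolutely. By \eqref{int}, it does for $j\le2$. We have $c_0=c_1=0$, because \eqref{Dq} is $C^1$ and vanishes for $x\le0$. If $c_0,\dots,c_m$ are defined, a Taylor expansion of $h_0$ gives
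\begin{equation}\label{taylor}
\int_0^TR_m\,d\tau=\sum_{j=2}^mc_j(-y)^j+O(y^{m+1}).
\end{equation}
When $\sigma\ge2y$ we have $z\le\lambda/2$, and Taylor's formula for $E$ yields
\begin{equation}\label{Rm}
|R_m|\le C_m\,(y/\sigma)^{m+1}e^{-\lambda^2/5}.
\end{equation}

\begin{proposition}\label{prop:red}
We have $c_2=0$, and $\Psi(\Lambda(y))=A(y)+O(D(y))$ as $y\to0$.
\end{proposition}

\begin{proof}
Take $m=2$ in \eqref{taylor}. By \eqref{Rm} and \eqref{dtau}, the range $\tau\ge\kappa(2y)$ contributes $O(y^2D(y))$. In the range $\tau\le\kappa(2y)$, the term $j=2$ of $R_2$ contributes $-y^2A(2y)$. The terms $j=0,1$ contribute $O(y^2\omega(2y))$ there, since $\kappa(2y)\le y^2$. Therefore
\begin{equation}\label{S}
S(y):=\frac1{y^2}\int_0^{\kappa(2y)}E(\lambda-z)\,d\tau=c_2+A(2y)+O(D(y)).
\end{equation}
As $0\le S(y)\le\Lambda(2y)^{-2}\to0$, we find $c_2=0$.

Taking $z$ as the variable of integration, we have
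\[
S(y)=\frac12\int_{\Lambda(2y)/2}^\infty E(\lambda-z)\frac{dz}{z^3},
\]
where $\lambda$ depends on $z$. In this range $\lambda\ge\Lambda(2y)$, so $S(y)\le\Psi(\Lambda(2y))$.

For a lower bound we distinguish two cases. If $\sigma\ge y/2$, then $\lambda\le\Lambda(y/2)$. If $\sigma<y/2$, then $z\ge2\lambda$ and $E(\lambda-z)\ge1-E(\lambda)\ge1-\omega(y/2)$. In both cases
\[
E(\lambda-z)\ge(1-\omega(y/2))\,E(\Lambda(y/2)-z).
\]
Since $\Lambda(y/2)\ge\Lambda(2y)$, this gives $S(y)\ge(1-\omega(y/2))\Psi(\Lambda(y/2))$. Altogether,
\[
S(y/2)\le\Psi(\Lambda(y))\le S(2y)+C\omega(y),
\]
and we conclude with \eqref{S} and \eqref{slow}.
\end{proof}

The next step separates a neutral mode from a decaying one, in the spirit of Filippas and Kohn \cite{FK}.

\begin{lemma}\label{lem:dich}
Either $D=O(A^3)$ as $y\to0$, or, for small $\tau$,
\begin{equation}\label{fast}
\lambda\ge\sigma^{-1/4},\qquad\text{equivalently}\qquad\lambda^5\ge\frac1{2\sqrt\tau}.
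\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:red}, $\omega\le C\Psi(\Lambda)^3\le C(A+D)^3$. Let a dot denote the derivative with respect to $\log(1/y)$. By \eqref{AD}, the ratio $r=D/(A+D)\in(0,1)$ satisfies
\[
\dot r=-r(1-r)+o(1).
\]
For each $\varepsilon\in(0,\frac12)$, we eventually have $\dot r\le-\varepsilon/4$ whenever $\varepsilon\le r\le1-\varepsilon$. Hence $r\to0$ or $r\to1$.

If $r\to0$, then $\omega=O(A^3)$ and $\dot A=o(A)$. So $X=D/A^3$ eventually satisfies $\dot X\le-X/2+C$, and is bounded.

If $r\to1$, then $\dot D=-(1+o(1))D$. So $\Lambda^{-2}\le CD\le y^{1/2}$ for small $y$, which is \eqref{fast}.
\end{proof}

\subsection{Proof of Theorem \ref{th:stefan}}

\emph{The log-log law.} Assume that $D=O(A^3)$. By Proposition \ref{prop:red} and \eqref{Psi},
\[
Z:=\frac1{4A(\sigma)}+\frac32=\lambda^2+o(1).
\]
By definition $\frac d{d\theta}A(\sigma)=-E''(\lambda)/8$, so that
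\[
\frac{dZ}{d\theta}=\frac{E''(\lambda)}{32A^2}\sim\frac{\lambda^5e^{-\lambda^2}}{\sqrt\pi}\sim\frac{Z^{5/2}e^{-Z}}{\sqrt\pi}.
\]
The derivative of $\sqrt\pi\,Z^{-5/2}e^Z$ thus tends to $1$, and we obtain
\begin{equation}\label{law}
\sqrt\pi\,\lambda^{-5}e^{\lambda^2}\sim\theta,\qquad\lambda^2=\log\theta+\frac52\log\log\theta-\frac12\log\pi+o(1).
\end{equation}
In particular $\lambda(\theta)-\lambda(\theta-1)=o(1/\lambda)$. By monotonicity and \eqref{lm},
\[
\lambda(\theta)\ge\mu(\theta)\ge\int_{\theta-1}^\theta\mu\ge\lambda(\theta-1)-2\big(\lambda(\theta)-\lambda(\theta-1)\big).
\]
Hence $\mu^2=\lambda^2+o(1)$, which is \eqref{rate}.

\medskip
\emph{The power laws.} Assume now \eqref{fast}. Then $e^{-\lambda^2/5}$ vanishes faster than any power of $\sigma$ or $\tau$, and all the $c_j$ are defined.

\begin{lemma}
The $c_j$ are not all zero.
\end{lemma}

\begin{proof}
Suppose that they are. Set $Q(\xi)=q(t,2\sqrt\tau\,\xi)$, and let $H_j$ be the Hermite polynomials for the weight $e^{-\xi^2}$. By \eqref{Dh},
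\[
\frac1{\sqrt\pi}\int_\R QH_je^{-\xi^2}d\xi=(2\sqrt\tau)^jh_t^{(j)}(0)=\int_0^\tau\Big(\frac\tau{\tilde\tau}\Big)^{j/2}E^{(j)}(\lambda(\tilde\tau))\,d\tilde\tau .
\]
By \eqref{fast}, $\tau^{1/20}\lambda\to\infty$. We can thus restrict ourselves to a sequence of times $\tau\to0$ at which this function attains its minimum over $(0,\tau]$. For $\tilde\tau\le\tau$ we then have $(\tau/\tilde\tau)^{1/2}\le\lambda(\tilde\tau)^{10}$, and also $\lambda(\tilde\tau)\ge\lambda=\lambda(\tau)$. Hence, for polynomials $P$ of degree at most $d$ with bounded coefficients,
\begin{equation}\label{poly}
\Big|\int_\R QPe^{-\xi^2}d\xi\Big|\le C_d\,\tau\lambda^{11d}e^{-\lambda^2}.
\end{equation}

The function $q$ solves the heat equation on $[s(t),x_1]$ and, for $t$ close to $T$, does not vanish at the endpoints. Its number of zeros there is therefore bounded by some $d$ as $t\to T$. Let $\xi_i$ be the points of $(-\infty,x_1/(2\sqrt\tau))$ where $Q$ changes sign, and take
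\[
P(\xi)=\prod_i\frac{\xi_i-\xi}{1+|\xi_i|}.
\]
Then $QP\ge0$ on this half-line. The rest of the line contributes $O(e^{-x_1^2/8\tau})$ to the integral in \eqref{poly}, which is $o(\tau e^{-\lambda^2})$ since $\tau\lambda^2\to0$.

As $u\ge0$, we have $Q\ge\tau\big(1-2(\xi+\lambda)_+^2\big)$, so $\xi_i+\lambda\ge1/\sqrt2$ for all $i$. On the interval $\frac14\le\xi+\lambda\le\frac12$ we thus have $Q\ge\tau/2$ and $\xi_i-\xi\ge1/5$. Since $|\xi_i|\le\lambda+(\xi_i-\xi)$, we also have $P\ge c\lambda^{-d}$ there. This interval contributes at least $c\,\tau\lambda^{-d}e^{\lambda/2}e^{-\lambda^2}$, which contradicts \eqref{poly} as $\lambda\to\infty$.
\end{proof}

Let $m\ge3$ be the first index with $c_m\ne0$. In \eqref{taylor}, the range $\sigma\ge2y$ contributes $O(y^{m+1})$ by \eqref{Rm}. So do the polynomial terms of $R_m$ in the range $\sigma\le2y$. Hence
\[
\int_0^{\kappa(2y)}E\big(\lambda(1-y/\sigma)\big)\,d\tau=c_m(-y)^m+O(y^{m+1}).
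\]
Here $\lambda\ge(2y)^{-1/4}$. For fixed $\varepsilon\in(0,1)$, the integral therefore lies between $\kappa((1-\varepsilon)y)$ and $\kappa((1+\varepsilon)y)$, up to $O(y^{m+1})$. It follows that
\begin{equation}\label{sign}
(-1)^mc_m>0,\qquad\kappa(y)\sim|c_m|\,y^m,
\end{equation}
which is case (b).

\medskip
\emph{Monotone solutions.} Let $\rho\ge0$, and suppose that \eqref{fast} holds. Convolve \eqref{Du} with $\Gamma_\tau$ and differentiate at $x=0$. Since $s<0$, the integral term gives a nonnegative contribution, so
\[
(\Gamma_\tau*u(t))'(0)\ge(\Gamma_T*\rho(0))(0)>0.
\]
On the other hand $q_{xx}=u-\mathbf 1_{\{x>s\}}$, whence $h_t'''(0)=(\Gamma_\tau*u(t))'(0)-\Gamma_\tau(\sigma)$. By \eqref{fast}, $\Gamma_\tau(\sigma)\to0$. Thus $c_3>0$, which contradicts \eqref{sign}. Theorem \ref{th:stefan} is proved. \qed

\subsection{Proof of Theorem \ref{th:BU}}

We already know \eqref{rate} and \eqref{law}. Let $n^*=\rho(T,\cdot)$. Then $n(t,x)=\rho(t,x+s(t))$ tends to $n^*(x)$ locally uniformly on $(0,\infty)$.

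\medskip
\emph{The mass of $n^*$.} Differentiate \eqref{Dq} twice and let $x\downarrow0$. As $E''$ decreases on $[2,\infty)$, dominated convergence gives $u(T,0^+)-1=2c_2=0$. Moreover $u(T,\infty)=M$ by \eqref{Du}, since $a$ is integrable. Hence $\int_0^\infty n^*=M-1$.

\medskip
\emph{The boundary layer.} Let $t_j\to T$ and $a_j=a(t_j)$. For large $j$, the functions $N_j(r,y)=N(t_j+r/a_j^2,y/a_j)$ are defined for $|r|\le1$ and take values in $[0,M]$. They solve
\[
\partial_rN_j=\partial_{yy}N_j+\beta_j(r)\,\partial_yN_j,\qquad N_j(r,0)=0,\qquad\partial_yN_j(r,0)=\beta_j(r),
\]
where $\beta_j(r)=a(t_j+r/a_j^2)/a_j$. Since $(a^{-2})'\to0$, we have $\beta_j\to1$ uniformly. By parabolic estimates for the Dirichlet problem, $N_j$ and $\partial_yN_j$ converge along a subsequence, locally uniformly on $(-1,1)\times[0,\infty)$. The limit solves the same problem with $\beta_j$ replaced by $1$. By Holmgren's uniqueness theorem and analyticity in $y$, it equals $1-e^{-y}$. Therefore $a^{-1}n(t,y/a)\to e^{-y}$ locally uniformly on $[0,\infty)$.

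It follows that, for each $R>1$, the function $n-\nu_a-n^*$ tends to $0$ in $L^1$ on $(0,R/a)\cup(1/R,R)$. For large $R$, this set carries all the mass of $\nu_a+n^*$ except an arbitrarily small part. Since $n$ and $\nu_a+n^*$ are nonnegative and have the same mass, \eqref{profile} follows.

\medskip
\emph{The singularity of $n^*$.} Differentiate \eqref{Dq} three times and set $z=x/(2\sqrt\tau)$:
\[
n^*(x)=O(1)+\frac1{2x}\int_{x/(2\sqrt T)}^\infty\big(-E'''(\lambda+z)\big)\,dz .
\]
Here $\lambda$ is evaluated at $\theta=\theta_x+2\log(2z)$, with $\theta_x=2|\log x|$. The ranges $z<\theta_x^{-2}$ and $z>\theta_x$ contribute $O(\theta_x^{-2})$ to the integral. In between, \eqref{law} gives $\lambda=\lambda_x+o(1/\lambda_x)$ uniformly, where $\lambda_x=\lambda(\theta_x)$. As $-E'''$ is positive and decreasing on $[2,\infty)$, the integral equals
\[
E''\big(\lambda_x+o(1/\lambda_x)\big)+O(\theta_x^{-2})\sim\frac2{\sqrt\pi}\lambda_xe^{-\lambda_x^2}\sim\frac2{\theta_x(\log\theta_x)^2}.
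\]
This is \eqref{final}. \qed

\section{Subcritical mass and the optimal self-similar rate}\label{sec:sub}

Lemma \ref{lem:psi} has another consequence: the Li--Yau inequality \cite{LY} for the heat equation remains true for \eqref{main}, with the same constant.

\begin{lemma}\label{lem:LY}
For any mass, $\partial_{xx}\log n\ge-1/(2t)$.
\end{lemma}

\begin{proof}
Starting from time $\varepsilon$ and letting $\varepsilon\to0$, we may assume that $\rho$ is positive and smooth up to $t=0$, with bounded derivatives. The function $K=k+1/(2t)$ is positive on the front for small $t$. For $x_0\in\R$, the function
\[
(2t\partial_x+x-x_0)^2\rho=\rho\,\big[4t^2K+(2t\phi_x+x-x_0)^2\big]
\]
solves the heat equation, has polynomial growth, and is nonnegative at $t=0$. It remains nonnegative as long as $K\ge0$ on the front. Since $x_0$ is arbitrary, $K\ge0$ everywhere during that time.

Now $K_t=K_{xx}+2\phi_xK_x+(2k-1/t)K$. If $K$ vanished on the front at a first time, the strong maximum principle and the Hopf lemma would give $K_x>0$ at that point. But $K_x=\psi=0$ there.
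\end{proof}

Set $g(t,x)=a\exp(-ax-x^2/4t)$. By Lemma \ref{lem:LY}, $\log(n/g)$ is convex in $x$, and it vanishes at $x=0$ together with its derivative. Hence
\begin{equation}\label{ng}
n\ge g,\qquad\text{and}\qquad x\mapsto\frac{n-g}{xg}\ \text{ is nondecreasing}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:sub}]
Let $\delta=\int(n-g)\,dx=\|n-g\|_{L^1}$ and $c=2ta$. From $(x+c)g=-2t\,g_x$ we get
\[
\int(x+c)g=c,\quad\int(x+c)^2g=c^2+2t(M-\delta),\quad\int(x+c)^3g=c\,(c^2+4t).
\]
The functions $(x+c)^2$ and $(n-g)/((x+c)g)$ are nondecreasing. Chebyshev's correlation inequality for the probability density $(x+c)g/c$ therefore gives $\int(x+c)^2(n-g)\ge(c^2+4t)\delta$. With $J=\int xn$, it follows that
\[
2t\delta\le\int(x+c)^2n-c^2-2Mt\le\int x^2n+\frac{J^2}{1-M}-2Mt .
\]
The right-hand side is constant in time, because $J'=(1-M)a$ and $\frac d{dt}\int x^2n=2M-2aJ$. Thus $\delta=O(1/t)$.

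We have $g=(2t)^{-1/2}G_\beta(x/\sqrt{2t})$ with $\beta=a\sqrt{2t}$. The mass of $G_\beta$ is $\int_0^\infty e^{-y-y^2/(2\beta^2)}dy$, whose derivative in $\beta$ is positive. This mass equals $M-\delta$, so $\beta=\alpha+O(1/t)$. For $\gamma\ge0$, set
\[
n_\gamma(t,x)=(\gamma+2t)^{-1/2}G_\alpha\big(x/\sqrt{\gamma+2t}\big).
\]
We have shown that $\|n-n_\gamma\|_{L^1}=O(1/t)$ for $\gamma=0$. Finally, for $\gamma\ne1$,
\begin{equation}\label{shift}
\|n_\gamma-n_1\|_{L^1}\sim\frac{|\gamma-1|}{4t}\,\|(yG_\alpha)'\|_{L^1}.
\end{equation}
Taking $\gamma=0$ gives the upper bound. Each $n_\gamma$ solves \eqref{main}, so $\gamma=2$ shows that the rate is attained.
\end{proof}

\begin{remark}\label{rem:32}
Proposition 1.4 in the arXiv version of \cite{LMM} states the rate $(1+2t)^{-3/2}$, which \eqref{shift} rules out. The argument there gives the decay $e^{-\tau}$ in the self-similar time. This time is $\tau=\frac12\log(1+2t)$, so the rate obtained is $(1+2t)^{-1/2}$.
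\end{remark}

\section{Critical mass and the optimal decay of the entropy}\label{sec:crit}

Let $M=1$, $H=H(n|\nu_\alpha)$ and $I=\int(n_x+an)^2/n$. The first moment stays equal to $1/\alpha$, and we recall from \cite[Section 5]{LMM} that
\begin{equation}\label{HI}
H'=-I,\qquad H(n|\nu_a)-H=\frac a\alpha-1-\log\frac a\alpha\ge0 .
\end{equation}

For large $t$, the speed $a$ lies between two positive constants. The lower bound is from \cite{LMM}: $N$ is a supersolution of the heat equation with $N(t,0)=0$ and $N(t,2/\alpha)\ge1/2$, so $\liminf a\ge\alpha/4$. For the upper bound, \eqref{ng} places a mass at least $e^{-5/4}$ in $(0,1/a)$ when $t,a\ge1$, while the boundedness of $H$ makes the densities $n(t)$ uniformly integrable.

We replace the HWI inequality used in \cite{LMM} by a weak logarithmic Sobolev inequality, in the spirit of \cite{CGG}.

\begin{lemma}\label{lem:weak}
There is $C_1$ such that $H\le C_1RI+C_1\int_R^\infty xn\,dx$ for all large $t$ and all $R\ge1$.
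\end{lemma}

\begin{proof}
Write $\Ent F=\int F\log\big(F/\int F\nu_a\big)\,\nu_a$. This functional is convex and homogeneous of degree one, hence subadditive. The Gaussian logarithmic Sobolev inequality, applied to radial functions in the plane, gives (see \cite{BL})
\[
\Ent(f^2)\le\frac4a\int_0^\infty xf_x^2\,\nu_a\,dx .
\]
Let $f=\sqrt{n/\nu_a}$, so that $I=4\int f_x^2\nu_a$. Let $\chi$ equal $1$ on $[0,R]$, vanish beyond $2R$, and be affine in between. With $M_R=\int_R^\infty n$, we get $\Ent(\chi^2f^2)\le C(RI+M_R)$.

Next set $\tilde n=(1-\chi^2)n$. Since $\log X\le X$,
\[
\Ent\big((1-\chi^2)f^2\big)=\int\tilde n\log\frac{\tilde n}{a\int\tilde n}+a\int x\tilde n\le\frac{\|\tilde n\|_\infty}a+a\int_R^\infty xn .
\]
Moreover $\|\tilde n\|_\infty\le\int_R^\infty|n_x|\le aM_R+\sqrt{M_RI}$. Adding the two bounds and using \eqref{HI} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
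Let $X$ and $B$ be independent random variables with densities $n^0$ and $\Gamma_t$. Comparison with the heat equation gives $N(t,x)\ge\mathbb P(|X+B|\le x)$. Hence, for fixed $\varepsilon>0$,
\[
\int_{\varepsilon t}^\infty xn\,dx\le2\,\mathbb E\big[X;X>\varepsilon t/2\big]+2\,\mathbb E\big[|B|;|B|>\varepsilon t/2\big]=o(t^{1-p}).
\]
Apply Lemma \ref{lem:weak} with $R=t/(pC_1)$. By \eqref{HI} we obtain $H'\le-pH/t+o(t^{-p})$, that is, $(t^pH)'\le o(1)$. Thus $H=o(t^{1-p})$.

For the optimality, take $n^0\sim x^{-p-1}(\log x)^{-2}$ at infinity, which has a finite moment of order $p$. With $s(0)=0$, we have $s(t)\le Ct$, and $u(t)\le\Gamma_t*u(0)$ by \eqref{Du}. Therefore, for large $t$,
\[
w:=1-N(t,t)\ge\tfrac12\,\mathbb P\big(X>t+s(t)\big)\ge c\,t^{-p}(\log t)^{-2}.
\]
Jensen's inequality on $(0,t)$ and on $(t,\infty)$ then gives
\[
H\ge w\log(we^{\alpha t})-w\ge c'\,t^{1-p}(\log t)^{-2}.\qedhere
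\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ang} S. Angenent, The zero set of a solution of a parabolic equation, \emph{J. Reine Angew. Math.} 390 (1988), 79--96.
\bibitem{AV} S. Angenent, J. J. L. Vel\'azquez, Asymptotic shape of cusp singularities in curve shortening, \emph{Duke Math. J.} 77 (1995), 71--110.
\bibitem{BHJ} G. Baker, B. Hambly, P. Jettkant, Particle systems and McKean--Vlasov dynamics with singular interaction through local times, arXiv:2503.08837.
\bibitem{BH} T. Blore, B. Hambly, A transform approach to the supercooled Stefan problem, arXiv:2609.24297.
\bibitem{BL} S. Bobkov, M. Ledoux, Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution, \emph{Probab. Theory Related Fields} 107 (1997), 383--400.
\bibitem{CHMV} V. Calvez, R. J. Hawkins, N. Meunier, R. Voituriez, Analysis of a nonlocal model for spontaneous cell polarization, \emph{SIAM J. Appl. Math.} 72 (2012), 594--622.
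\bibitem{CGG} P. Cattiaux, I. Gentil, A. Guillin, Weak logarithmic Sobolev inequalities and entropic convergence, \emph{Probab. Theory Related Fields} 139 (2007), 563--603.
\bibitem{ESS} L. Escauriaza, G. Seregin, V. \v Sver\'ak, Backward uniqueness for the heat operator in a half-space, \emph{St. Petersburg Math. J.} 15 (2004), 139--148.
\bibitem{FP77} A. Fasano, M. Primicerio, General free-boundary problems for the heat equation I, \emph{J. Math. Anal. Appl.} 57 (1977), 694--723.
\bibitem{FP81} A. Fasano, M. Primicerio, New results on some classical parabolic free-boundary problems, \emph{Quart. Appl. Math.} 38 (1981), 439--460.
\bibitem{FK} S. Filippas, R. V. Kohn, Refined asymptotics for the blowup of $u_t-\Delta u=u^p$, \emph{Comm. Pure Appl. Math.} 45 (1992), 821--869.
\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, Singularity formation in the one-dimensional supercooled Stefan problem, \emph{European J. Appl. Math.} 7 (1996), 119--150.
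\bibitem{KE} J. R. King, J. D. Evans, Regularization by kinetic undercooling of blow-up in the ill-posed Stefan problem, \emph{SIAM J. Appl. Math.} 65 (2005), 1677--1707.
\bibitem{KW} D. Kriventsov, G. S. Weiss, A complete classification of singularities for radial solutions of the Stefan problem, arXiv:2610.05434.
\bibitem{LMM} T. Lepoutre, N. Meunier, N. Muller, Cell polarisation model: the 1D case, arXiv:1301.3684.
\bibitem{LY} P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, \emph{Acta Math.} 156 (1986), 153--201.
\bibitem{Lou} B. Lou, The zero number diminishing property under general boundary conditions, arXiv:1809.00309.
\bibitem{Munoz} S. Munoz, Free boundary regularity and well-posedness of physical solutions to the supercooled Stefan problem, arXiv:2506.18741.
\end{thebibliography}

\end{document}
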